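# Nonunique tangent maps at infinity for harmonic maps into a real-analytic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed real-analytic Riemannian manifold $N$ and a smooth harmonic map $\mathbb R^4\to N$ with bounded normalized energy and a continuum of tangent maps at infinity. All of them are strong $W^{1,2}_{\rm loc}$ limits. Thus analyticity of the target does not imply uniqueness of tangent maps at infinity. For the same target, convergence to a unique tangent map can be arbitrarily slow.

## 1. Introduction

Let $N$ be a closed Riemannian manifold and $u:\mathbb R^n\to N$ a harmonic map with
$$\sup_{R>0}R^{2-n}\int_{B_R}|du|^2<\infty. \tag{1}$$
A *tangent map at infinity* is a limit of $u(R_i\,\cdot)$ with $R_i\to\infty$. Tangent maps at a point are defined similarly. The basic question is whether the limit depends on the sequence.

**Known results.** Simon [S1, S2] proved uniqueness when $N$ is real-analytic and one sequence of rescalings converges smoothly away from the origin. The convergence is then at least logarithmic, and logarithmic rates occur [AS, GW]. Caniato and Parise [CP] gave a new proof for energy minimizers through a symmetric log-epiperimetric inequality. They also proved uniqueness at infinity for minimizers with analytic target, assuming that one tangent map is smooth away from the origin.

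White [W] showed that uniqueness at a point can fail for $C^\infty$ targets. His example builds the oscillation into the metric through a flat function, which is impossible for an analytic metric. The recent counterexamples for stationary maps in [JLY, LW] concern the size of the singular set and the stationarity of tangent maps, and do not give nonuniqueness.

These results leave open whether analyticity alone forces uniqueness. To my knowledge no counterexample with analytic target was known, at a point or at infinity. We give one at infinity.

Write $X=(x,x_4)\in\mathbb R^3\times\mathbb R$. Let $N=S^4\times S^3\times(\mathbb R/2\pi\mathbb Z)^2$ and
$$\Phi_\vartheta(X)=\Big(\big(0,\tfrac{X}{|X|}\big),\ \big(0,\tfrac{x}{|x|}\big),\ 0,\ \vartheta\Big)\in N.$$

**Theorem A.** *There are a real-analytic metric $G$ on $N$ and a smooth harmonic map $u:\mathbb R^4\to(N,G)$ satisfying (1) with the following properties. Every sequence $R_i\to\infty$ has a subsequence along which $u(R_i\,\cdot)$ converges strongly in $W^{1,2}_{\rm loc}$. The set of limits is $\{\Phi_\vartheta:\vartheta_-\le\vartheta\le\vartheta_+\}$, where $-\pi/2<\vartheta_-<\vartheta_+<\pi/2$.*

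**Theorem B.** *Let $\epsilon(R)>0$ be any function tending to $0$ as $R\to\infty$. There is a smooth harmonic map $u:\mathbb R^4\to(N,G)$ satisfying (1) such that $u(R\,\cdot)\to\Phi_{\pi/2}$ strongly in $W^{1,2}_{\rm loc}$, but*
$$\epsilon(R)^{-1}\,\big\|\operatorname{dist}\big(u(R\,\cdot),\Phi_{\pi/2}\big)\big\|_{L^2(S^3)}\to\infty .$$

Adding dummy variables gives examples in every dimension $n\ge4$. Four is the lowest dimension in which such an example can exist. In $\mathbb R^3$, strong convergence to a tangent map is smooth convergence away from the origin, so Simon's method applies.

Theorem A also has a local consequence. Rescaling $u$ gives smooth harmonic maps $u_i:B_1\to N$ of bounded energy, and radii $r_i\to0$, such that the drop in normalized energy between the radii $1$ and $r_i$ tends to zero, while $u_i$ and $u_i(r_i\,\cdot)$ converge to different cones. So, even for analytic targets, the energy drop does not control how far the approximating cone moves.

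The maps constructed here are not energy minimizing. This paper does not decide uniqueness for minimizers, or uniqueness at a finite singular point.

**The mechanism.** We start from smooth harmonic maps $\varphi_\sigma$ on $S^3$ that become singular as $\sigma\to\infty$. A small analytic perturbation of the target makes $\sigma$ increase slowly with $\log|X|$. The singular limit has infinite Morse index, so infinitely many Jacobi eigenvalues cross zero, at values $\sigma_j\to\infty$.

At each crossing we excite the new Jacobi field just enough to stop $\sigma$, and hold it there for a prescribed time. During that time the Jacobi field exerts a weak force on an angle $\theta$, with a sign that we choose. Long waits with alternating signs make $\theta$ oscillate forever.

Encoding a potential in a warped target metric is a device from [GW, W]. The instability we use is that of the equator map [JK], which also underlies the infinite families of harmonic maps in [BC, CW].

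## 2. The target and the equation

Put $R=|X|$, $t=\log R$, $\hat x=x/|x|$ and $\omega=X/R=(\omega',\cos\phi)$, where $\omega'=\sin\phi\,\hat x$. Let $S$ be the unit sphere of the domain. Set $\varrho=\max(1,R)$, $D=\varrho\nabla$ and $|z|_1=|z|+|Dz|$.

Points of $N$ are written $(U,V,\zeta,\theta)$, where
$$U=(U_0,\bar U),\quad \bar U=(U',U_4),\quad V=(V_0,V'),\quad U',V'\in\mathbb R^3,\quad p=|V'|^2 .$$
With $|Y\wedge dY|^2=|Y|^2|dY|^2-(Y\cdot dY)^2$, define
$$\gamma_1=|\bar U\wedge d\bar U|^2,\qquad \gamma_2=|V'\wedge dV'|^2,\qquad \gamma_3=\big(V'\cdot(U_4\,dU'-U'\,dU_4)\big)^2 .$$
Let $w=10-8p$ and $P=-12p+12p^2-4p^3$, and set
$$
\begin{aligned}
g&=K\big(|dU|^2-\tfrac13\gamma_1\big)+w|dV|^2+P\gamma_1+(4p-3)\gamma_2+(6-10p+4p^2)\gamma_3,\\
\Psi&=(2-U'\cdot V')\,(V_0^2|U'|^2)^k,\\
H&=-\tfrac34\sin^2\zeta-\eta\Psi+V_0^{2m}\sin^5\zeta\,\sin\theta,\\
G&=g-\tfrac12\sin^2\zeta\,\gamma_2+\tfrac13H\gamma_1+d\zeta^2+d\theta^2 .
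\end{aligned}
$$
We will fix a large $K$, then large integers $m$ and $k$, and finally a small $\eta\in(0,1)$.

Since $0\le\gamma_2\le p|dV|^2$, the terms in $dV$ sum to at least $2|dV|^2$. The terms in $dU$ sum to at least $(\frac23K-C)|dU|^2$, with $C$ absolute. So $G$ is a real-analytic Riemannian metric when $K$ is large.

The group $O(3)\times O(1)$ acts on the domain. It acts isometrically on $N$, with $O(3)$ acting on $U'$ and $V'$, and $O(1)$ on $U_4$. **All maps and sections below are equivariant, and all functions are invariant.** The tension field of an equivariant map is equivariant, so equivariant variations suffice to test harmonicity.

### A degenerating family of cones

Use angles defined by
$$U=(\cos\psi,\ \sin\psi\sin\beta\,\hat x,\ \sin\psi\cos\beta),\qquad V=(\cos\alpha,\ \sin\alpha\,\hat x).$$
For $\psi\equiv\pi/2$, the $g$-energy of a map on $S$ is a constant multiple of
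$$\int_0^{\pi/2}\Big[\big(w\alpha'^2+(\tfrac23K+B)\beta'^2\big)\sin^2\phi+2Z+2(\tfrac23K+P)\sin^2\beta\Big]d\phi, \tag{2}$$
where $p=\sin^2\alpha$, $B=-6p+2p^2$ and $Z=10p-11p^2+4p^3$.

**Lemma 1.** *For every $\sigma$, the map*
$$\varphi_\sigma(\omega)=\Big((0,\omega),\ \frac{(1,\sigma\omega')}{\sqrt{1+\sigma^2|\omega'|^2}}\Big)$$
*is harmonic from $S$ to $(S^4\times S^3,g)$.*

*Proof.* The $\psi$-equation holds because $U_0\mapsto-U_0$ is an isometry. We have $\beta=\phi$ and $\tan\alpha=\sigma\sin\phi$, so $\alpha'=\cot\phi\sin\alpha\cos\alpha$. The terms containing $K$ are critical because the identity of $S^3$ is harmonic. Our polynomials satisfy
$$P=B+p(1-p)B_p,\qquad 2Z_p=(1-p)(2w+pw_p),\qquad 2Z_p+2P_p=-w-B_p .$$
The $\beta$-equation is $(B\sin^2\phi)'=P\sin2\phi$, which is the first identity. After removing a factor $\sin\alpha\cos\alpha$, the $\alpha$-equation is
$$w\cos2\phi+\big((1-2p)w+p(1-p)w_p\big)\cos^2\phi-B_p\sin^2\phi=2Z_p+2P_p\sin^2\phi .$$
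For fixed $p$, both sides are affine in $\sin^2\phi$. At $\sin^2\phi=0$ and $1$ we obtain the other two identities. ∎

### Coordinates

On $\{V'=0\}$, the metric $g$ restricts to $K(d\psi^2+A(\psi)g_S)$, where $A=\sin^2\psi-\frac13\sin^4\psi$. The map
$$U_*(X)=(1,X)/\sqrt{1+R^2}$$
is harmonic for this metric, because $\psi_*=\arctan R$ solves $\psi_{tt}+2\psi_t=\frac32A'(\psi)$.

A section $z=(z_1,z_2,\zeta)$ of $U_*^*TS^4\oplus\mathbb R^3\oplus\mathbb R$ and a function $\theta$ define a map $\mathbb R^4\to N$ by
$$U=\frac{U_*+z_1}{|U_*+z_1|},\qquad V=\frac{(1,z_2)}{\sqrt{1+|z_2|^2}} .$$
Let $\mathcal T(z,\theta)$ be $\varrho^2$ times the $z$-component of its tension field. The map is harmonic exactly when
$$\mathcal T(z,\theta)=0,\qquad \varrho^2\Delta\theta=\mathcal H(z,\theta):=\tfrac16V_0^{2m}\sin^5\zeta\,\cos\theta\ \varrho^2\operatorname{tr}(U^*\gamma_1). \tag{3}$$
When $\eta=0$, the section $z=0$ solves the first equation. Let $\mathcal L$ be the linearization there.

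For $R>0$, identify $T_{U_*}S^4$ with $\mathbb R\oplus T_\omega S$ by round parallel transport along meridians. For $t\ge0$,
$$\mathcal T=z_{tt}+2z_t+\Delta_Sz+\mathcal N(e^{-t},\omega,z,Dz,\theta,D\theta). \tag{4}$$
Here $\mathcal N$ is smooth up to $e^{-t}=0$. For $|z_1|\le1$, it and its derivatives grow at most polynomially in $z_2$, $Dz$ and $D\theta$.

At $e^{-t}=0$, the cone $\varphi_\sigma$ is $z=\sigma J$, where $J=(0,\omega',0)$. For $\eta=0$, the linearization at this cone is
$$\partial_t^2+2\partial_t-L_\sigma,\qquad\text{and}\qquad L_\sigma J=0 .$$
The Jacobi operator $L_\sigma$ has principal part $-\Delta_S$. It is self-adjoint for the $L^2$ product $\langle\cdot,\cdot\rangle_\sigma$ induced by $g+d\zeta^2$. Its coefficients and their derivatives are bounded by powers of $1+\sigma$. So are the constants comparing $\langle\cdot,\cdot\rangle_\sigma$ with a fixed $L^2$ product.

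## 3. Linear analysis

Nonconstant invariant spherical harmonics have eigenvalue at least $8$. An equivariant vector field $Y$ on $S$ is the gradient of an invariant function. Bochner's formula therefore gives
$$\int_S(\operatorname{div}Y)^2=\int_S\big(|\nabla Y|^2+2|Y|^2\big)\ge8\int_S|Y|^2,\qquad \int_S\big(|\nabla Y|^2-2|Y|^2\big)\ge\frac12\int_S(\operatorname{div}Y)^2 . \tag{5}$$
The operator $L_\sigma$ splits into a $(U,V)$-block and a $\zeta$-block.

**Lemma 2.** *For large $K$ there is $c>0$ such that, for all $\sigma\ge0$, the $(U,V)$-block has kernel $\mathbb RJ$ and no other spectrum in $(-c,c)$.*

*Proof.* Variations of $\psi$ decouple by reflection. Since $\frac32A''(\pi/2)=-1$, their operator is $-\Delta_S-1$ plus a potential that is $O(1/K)$ uniformly in $\sigma$. Its eigenvalues are within $O(1/K)$ of $-1,7,23,\dots$

For variations $(\hat\beta,\hat\alpha)$ use the norm $\|f\|^2=\int_0^{\pi/2}(f'^2\sin^2\phi+f^2)\,d\phi$. Write the second variation of (2) as $KQ_0(\hat\beta)+Q_1(\hat\beta,\hat\alpha)$. Applying (5) to $Y=\hat\beta\partial_\phi$ gives $Q_0\ge c\|\hat\beta\|^2$. The form $Q_1$ is bounded uniformly in $\sigma$ and $K$, because $|\alpha'|\sin\phi\le1$.

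Let $\iota=\partial_\sigma\alpha=\sin\phi/(1+\sigma^2\sin^2\phi)$. By Lemma 1, $(0,\iota)$ lies in the kernel of $Q_1$. Integration by parts then gives
$$Q_1(0,\iota f)=\int_0^{\pi/2}w\,\iota^2f'^2\sin^2\phi\,d\phi .$$
Put $\phi_0=1/(1+\sigma)$. We have $\iota\asymp\phi$ below $\phi_0$, $\iota\asymp\phi_0^2/\phi$ above $\phi_0$, and $|\iota'|\sin\phi\le\iota$. When $f(\phi_0)=0$, Hardy's inequalities read
$$\int_0^{\phi_0}\phi^2f^2\le C\int_0^{\phi_0}\phi^4f'^2,\qquad \int_{\phi_0}^{\pi/2}\phi^{-2}f^2\le4\int_{\phi_0}^{\pi/2}f'^2 .$$
Hence $Q_1(0,\hat\alpha)\ge c\|\hat\alpha\|^2$ whenever $\hat\alpha(\phi_0)=0$.

Subtracting a multiple of $\iota$ achieves this normalization without changing $Q_1$. For large $K$ the cross term can then be absorbed. So the second variation controls the squared $L^2$ distance to $\mathbb RJ$, uniformly in $\sigma$. ∎

Fix $K$. The $\zeta$-block is
$$-\Delta_S-\frac34-\frac{p^2}{\sin^2\phi},\qquad p=\frac{\sigma^2\sin^2\phi}{1+\sigma^2\sin^2\phi}.$$
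Its eigenvalues $\lambda_0<\lambda_1<\cdots$ are simple and strictly decreasing in $\sigma\ge0$. Let $e_j(\sigma)$ be the normalized eigenfunctions, chosen positive at $\phi=0$. We have $\lambda_0\le-\frac34$. Since $p^2/\sin^2\phi\le\sigma^2/4$, we also have $\lambda_1\ge1$ for $\sigma\le5$.

**Lemma 3.** *For each $j\ge1$, $\lambda_j$ has a unique zero $\sigma_j$. There are constants $c,q>0$ and an integer $m$ such that, for all $j\geq1$:*

*(a) $\log\sigma_j=2\pi j/\sqrt3+O(1)$ and $\sigma_{j+1}-\sigma_j\ge c$.*

*(b) $-\lambda_j'(\sigma)\ge c\sigma^{-q}$ whenever $|\lambda_j(\sigma)|\le1$. For all $\sigma\ge0$,*
$$|\lambda_j(\sigma)|\ge c(1+\sigma)^{-q}\min(1,|\sigma-\sigma_j|).$$

*(c) At $\sigma=\sigma_j$, $\ \int_S(1-p)^me_j^5\ge c\sigma_j^{-3}$.*

*Proof.* Let $\sigma\ge1$ and $\mathcal V=p^2+\frac34\sin^2\phi$. Let $y$ be the regular solution of $(\sin^2\phi\,y')'+\mathcal Vy=0$ on $[0,\pi/2]$ with $y(0)=1$. In the variable $s=\log\tan(\phi/2)$,
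$$y_{ss}+\cos\phi\,y_s+\mathcal Vy=0 .$$
Since $\mathcal V$ increases, $y^2+y_s^2/\mathcal V$ decreases. Thus $|y|\le1$. Since $\mathcal V\le2\sigma^2\sin^2\phi$, integration gives $y\ge1-\sigma^2\phi^2$. In particular $y\ge\frac34$ for $\phi\le1/(2\sigma)$.

(a) Write $\frac2{\sqrt3}(y_s+\frac12y)+iy=re^{i\varpi}$, with $\varpi=\pi/3$ at $\phi=0$. The interval $1/(2\sigma)\le\phi\le\pi/2$ has $s$-length $\log\sigma+O(1)$. On it,
$$\int\big(|1-\cos\phi|+|1-\mathcal V|\big)\,ds\le C.$$
Comparison with $y_{ss}+y_s+y=0$ gives, at $\phi=\pi/2$,
$$\varpi=\tfrac{\sqrt3}2\log\sigma+O(1),\qquad r\asymp\sigma^{-1/2}.$$
By Sturm's theorem each $\lambda_j$ eventually becomes negative, and it vanishes exactly when this angle equals $j\pi+\pi/3$. The Wronskian identity gives
$$\partial_\sigma\varpi=\frac{2}{\sqrt3\,r^2}\int_0^{\pi/2}\partial_\sigma\mathcal V\;y^2\,d\phi\le C,$$
because $0\le\partial_\sigma\mathcal V\le C/\sigma$. Both assertions follow.

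(b) We have
$$-\lambda_j'=\int_S\frac{4\sigma^3\sin^2\phi}{(1+\sigma^2\sin^2\phi)^3}\,e_j^2\ \ge\ c\sigma^{-3}\int_S\sin^2\phi\;e_j^2 .$$
If $|\lambda_j|\le1$, elliptic estimates bound $\|e_j\|_\infty$ by a power of $\sigma$. So at least half of $\int e_j^2$ lies where $\sin\phi$ exceeds a fixed negative power of $\sigma$. This proves the first bound. The second follows by integration and monotonicity, after decreasing $c$.

(c) In $\int_S(1-p)^my^5$, the region $\phi\le1/(2\sigma)$ contributes at least $cm^{-3/2}\sigma^{-3}$. The region $1/(2\sigma)\le\phi\le\pi/2$ contributes at most $C(1+\pi^{-2})^{2-m}\sigma^{-3}$ in absolute value. Choose $m$ large, and use $e_j=y/\|y\|_{L^2}$ with $\|y\|_{L^2}\le C$. ∎

Fix this $m$. The next lemma lets us solve the equation across the origin.

**Lemma 4.** *There is a linear right inverse $\mathcal L^{-1}$ on bounded sections with compact support. If $f$ is supported in $\overline B_{R_*}$, with $R_*\ge2$, then*
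$$|\mathcal L^{-1}f|_1\le CR_*\,\varrho^{-1/2}\|f\|_\infty .$$

*Proof.* The operator splits into three blocks. Up to constant factors, the quadratic forms for $\zeta$ and $z_2$ are
$$\int\Big(|\nabla\zeta|^2-\frac{3\sin^4\psi_*}{4R^2}\zeta^2\Big),\qquad \int\Big(|\nabla z_2|^2-\frac{3\sin^4\psi_*}{R^2}|z_2|^2\Big) .$$
The Hardy constant in $\mathbb R^4$ is $1$. It is $4$ for functions with zero spherical means, such as the components of $z_2$. So both forms are coercive.

Write $z_1=\hat\psi\,\partial_\psi+Y$, where $Y$ is tangent to $S$ and is measured in $g_S$. The form for $z_1$ is a constant multiple of
$$\int\Big[|\nabla\hat\psi|^2+A|Y_R|^2+R^{-2}\Big(\tfrac32A''\hat\psi^2+2A'\hat\psi\operatorname{div}Y+A\big(|\nabla_SY|^2-2|Y|^2\big)\Big)\Big].$$
The radial sections $\hat\psi(R)\partial_\psi$ decouple from the rest. Their equation has the positive solution $\iota_*=R/(1+R^2)$, generated by dilations. For radial data, variation of constants gives
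$$\hat\psi(R)=\iota_*(R)\int_0^R\frac{1}{r^3\iota_*(r)^2}\int_0^r\iota_*\,\varrho^{-2}f\,s^3\,ds\,dr=O\Big(R_*\frac{1+\log\varrho}{\varrho}\|f\|_\infty\Big).$$

Now suppose that $\hat\psi$ has zero spherical means. Positivity of $\iota_*$ implies $\int(\hat\psi_R^2+\frac32A''R^{-2}\hat\psi^2)\ge0$. Also $A'^2\le4A\cos^2\psi_*$. By (5), the form is therefore at least
$$\int\frac{1-\cos\psi_*}{R^2}\Big(8\hat\psi^2+\tfrac12A(\operatorname{div}Y)^2\Big)\ge c\int\varrho^{-2}|z_1|^2 .$$
By Gårding's inequality it also controls $\int|\nabla z_1|^2$.

In each coercive block, Lax–Milgram gives a solution with $\int\varrho^{-2}|z|^2\le CR_*^2\|f\|_\infty^2$. Interior estimates on $B_2$ and on dyadic annuli finish the proof. ∎

## 4. Waiting at a crossing

The following planar system will describe the solution near each $\sigma_j$. Its saddle point $(\xi,b)=(0,1)$ is where the solution waits.

**Lemma 5.** *There is a constant $C_0$ with the following property. Let $\Lambda\ge C_0$ and $\tau_*\ge C_0\Lambda$, and let $r_1,r_2$ be measurable functions with $|r_i|\le\rho\le1/C_0$. The system*
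$$\xi'=b^2-1+r_1,\qquad b'=\xi b+r_2,\qquad \xi(0)=\Lambda \tag{6}$$
*has exactly one solution with $\xi+b\ge\frac12$ on $[0,\tau_*]$ and $\xi+b=\frac12$ at $\tau_*$.*

*This solution first reaches $\xi=-\Lambda$ at a time in $[\tau_*,\tau_*+C_0\Lambda]$, and does so transversally. Until then, $|\xi|\le\Lambda$ and $(1+|\xi|)|b|\le C_0$. Moreover,*
$$\int_0^{\tau_*}(b-1)^2\,d\tau\le C_0(\Lambda+\rho\tau_*). \tag{7}$$

*Proof.* Put $\nu=\xi+b$ and $\ell=b\nu$. Then
$$\nu'=\ell-1+O(\rho),\qquad b'=b(\nu-b)+O(\rho),\qquad \ell'=\ell\nu-b+O\big(\rho(|\nu|+|b|)\big).$$

*Shooting.* We use Ważewski's argument in
$$\mathcal D=\{\nu\ge\tfrac12,\ -1\le b\le\tfrac32,\ \ell\le2\}.$$
The vector field points strictly inward across $b=\frac32$. It points strictly outward across the two disjoint closed parts of the boundary
$$E_-=\{\nu=\tfrac12\}\cup\{b=-1\},\qquad E_+=\{\ell=2\}.$$
The initial segment $\mathcal D\cap\{\xi=\Lambda\}$ joins $E_-$ to $E_+$. On this segment the exit time is continuous with values in $[0,\infty]$, and exit through either part is an open condition. Hence some solution exits through $E_-$ at exactly the time $\tau_*$.

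*Behaviour before $\tau_*$.* Suppose that $\nu\ge5$ and $\ell\ge\frac14$ at some time. Then $\ell'\ge\ell$ and $\nu'\ge-1$ for as long as $\nu\ge2$. The solution would reach $E_+$ first, within time $\log8<3$.

So $\ell<\frac14$ and $\nu'\le-\frac12$ whenever $\nu\ge5$. The solution thus enters the compact set $\mathcal D\cap\{\nu\le5\}$ at a time $\tau_1\le2\Lambda$ and stays there until $\tau_*$. On that set,
$$\big(\xi(b^2-1)\big)'=(b^2-1)^2+2\xi^2b^2+O(\rho)\ge c(b-1)^2-C\rho .$$
This proves (7). For large $C_0$ it also shows that $b>\frac12$ at some time in $[\tau_1,\tau_*]$.

While $\nu\ge\frac12$, each of the conditions $b\ge\frac14$ and $b\le-\frac1{20}$ persists once it holds. While $\nu\ge5$, so does $\ell\le-\frac14$, which would force $b(\tau_1)\le-\frac1{20}$. It follows that $|\ell|\le\frac14$ and $\xi'<0$ on $[0,\tau_1]$. It also follows that $b(\tau_*)\in[\frac14,\frac32]$, and hence $\nu(\tau_*)=\frac12$.

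*Behaviour after $\tau_*$.* For $\rho=0$, solutions starting from this last segment satisfy
$$0<b\le\tfrac32,\qquad \nu'\le-\tfrac14,\qquad b'\le\nu b,\qquad |\xi'|\le2.$$
After a fixed time they lie in $\{\xi<-3,\ |\xi b|<\frac12\}$. For small $\rho$, our solution then lies in $\{\xi\le-2,\ |\xi b|\le1\}$. This set is forward invariant, since
$$(\xi b)'=\xi(\xi b+r_2)+b\xi' .$$
On it $\xi'\le-\frac12$. This gives the remaining bounds.

*Uniqueness.* Let $(\hat\xi,\hat b)$ be the difference of two distinct solutions and $(\bar\xi,\bar b)$ their average. The ratio $\varsigma=\hat\xi/\hat b$ starts at $0$ and satisfies
$$\varsigma'=\bar b(2-\varsigma^2)-\bar\xi\varsigma .$$
Since $\bar\xi+\bar b>0$, the right side is positive at $\varsigma=-1$ and negative at $\varsigma=2$. So $\varsigma$ stays in $(-1,2)$, and $\hat b$ cannot vanish. Therefore $\hat\xi+\hat b\ne0$ at $\tau_*$, a contradiction. ∎

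## 5. The construction

### Scales

Put
$$\mu_j=\eta\sigma_j^{-2k},\qquad \varepsilon_j=\mu_j^{1/30},\qquad \delta_j=\varepsilon_j^3,\qquad W_j=[\sigma_j-4\delta_j,\ \sigma_j+4\delta_j].$$
Choose **arbitrary** signs $s_j=\pm1$ and times $T_j\ge\mu_j^{-2}$. Let $t_0=0$, $t_j=T_1+\dots+T_j$ and $I_j=(t_{j-1},t_j]$. On $I_j$ we write $\mu,\varepsilon,\delta$ for $\mu_j,\varepsilon_j,\delta_j$. For $t\le0$ we use $j=1$.

The notation $O_*(Y)$ means a quantity bounded by $C\sigma_j^qY$. Here $C$ and $q$ are independent of $j$, of small $\eta$, and of the signs and times. The constant $C$ may depend on $k$, but **the exponent $q$ does not**. We write $Y\approx Y'$ if each is $O_*$ of the other.

Only finitely many such estimates occur. By Lemma 3(a), we can choose $k$ large and then $\eta$ small so that, for each of them,
$$\sum_jC\sigma_j^q\,\varepsilon_j^{1/2}\quad\text{is as small as we wish.} \tag{8}$$
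We use this without further comment. In particular, the windows $W_j$ are disjoint.

The scales on adjacent intervals are comparable. If $s\in I_i$, $t\in I_j$ and $|i-j|\ge2$, then $|t-s|\ge c\mu_{\max(i,j)}^{-2}$. So when we integrate against a kernel that decays at least like $e^{-\mu_i|t-s|}$, nonadjacent intervals contribute $O_*(\mu_j^{10})$. We may therefore treat the scales as constant in all such integrals below. Also,
$$e^{-t/2}=O_*(\mu^{10})\qquad\text{for }t\ge\mu_1^{-1/2}. \tag{9}$$

### The slow modes and the force on them

Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. For $\sigma\in W_j$ put
$$e(\sigma)=\chi\Big(\frac{\sigma-\sigma_j}{2\delta_j}\Big)e_j(\sigma),\qquad \pi_2f=\chi\Big(\frac{\sigma-\sigma_j}{\delta_j}\Big)\langle f,e_j\rangle_\sigma ,$$
where $e_j$ is regarded as a section with only a $\zeta$-component. Outside the windows set $e=0$ and $\pi_2=0$. Define
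$$M=\langle J,J\rangle_\sigma,\qquad \pi_1f=\langle f,J\rangle_\sigma/M,\qquad \Pi_\sigma f=(\pi_1f)J+(\pi_2f)e .$$

Assume that $1+\sigma\asymp\sigma_j$. The operator $1-\Pi_\sigma$ commutes with $L_\sigma$ and has norm at most one. By Lemmas 2 and 3, it annihilates every eigenvector with $|\lambda|<d_j$, for some $d_j\approx\delta_j$ with $d_j\le\delta_j$. On $W_j$, the eigenvalue $\lambda_j$ is separated from the rest of its block by a gap $\approx1$. So $\lambda_j'$, $\lambda_j''$, and the $C^2$ norms of $e_j$ and $\partial_\sigma e_j$ are $O_*(1)$ there.

Let $\bar\Psi(\sigma)=\int_S\Psi(\varphi_\sigma)$. The integrand is
$$(2-\sin\phi\sin\alpha)(\sin\phi\cos\alpha)^{2k},$$
and both factors decrease with $\sigma$. Differentiating, and restricting to $\sin\phi\ge\frac12$ for the lower bound, we get
$$c(1+\sigma)^{-2k-3}\le-\bar\Psi'\le C(1+\sigma)^{-2k}\qquad(\sigma\ge0).$$
Hence the speed
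$$v(\sigma)=-\frac{\eta\bar\Psi'(\sigma)}{4M(\sigma)}>0$$
satisfies $v\approx\mu$ and $v'=O_*(\mu)$.

If $|z-\sigma J|\le1/(1+\sigma)$, then $V_0|U'|\le C/(1+\sigma)$. So $\eta\Psi$ and its derivatives of any fixed order are $O_*(\mu)$ there.

Fix numbers $\sigma$ and $a=O_*(\mu^{1/2})$. Suppose that at a time $t\ge0$ we have $|z-\sigma J-ae|_1=O_*(\mu/\delta)$ and $|D\theta|\le1$. Taylor expansion of (4) gives
$$\mathcal T(z,\theta)=z_{tt}+2z_t-L_\sigma z+F+O_*\big(\mu^{3/2}/\delta+e^{-t}(|z|_1+\eta)\big). \tag{10}$$
Here $F=F(\sigma,ae)=O_*(\mu)$ is the sum of the term linear in $\eta$ and the term quadratic in $ae$, both evaluated at the cone $\sigma J$. The terms involving $\theta$ have order at least four in $(\zeta,D\zeta)$. The form of the last error uses $\mathcal T(0,\theta)=0$ for $\eta=0$.

The metric is even in $\zeta$ up to terms of order five, so $F$ has no $\zeta$-component. To find its component along $J$, differentiate the energy $\frac12\int_S|du|^2$ in $\sigma$ with $\zeta=ae$ held fixed. The $g$-energy of $\varphi_\sigma$ is constant by Lemma 1, so the first variation formula gives
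$$\pi_1F=-2v(\sigma)-\frac{\lambda_j'(\sigma)}{2M(\sigma)}\,a^2\|e\|_{L^2}^2,\qquad \pi_2F=0. \tag{11}$$

At $\sigma=\sigma_j$, define positive numbers $v_j,a_j,\Omega_j$ by
$$v_j=v(\sigma_j),\qquad a_j^2=-4Mv_j/\lambda_j',\qquad \Omega_j^2=-\tfrac12\lambda_j'v_j .$$
Then $a_j\approx\Omega_j\approx\mu_j^{1/2}$. The amplitude $a_j$ is the one at which $\pi_1F$ vanishes.

### The unknowns

Let $t_*=7\log(1/\varepsilon_1)$. Let $\mathcal C$ be the set of measurable quadruples $(f,f_1,f_2,h)$, where $f$ is a section over $\mathbb R^4$, $f_1$ and $f_2$ are functions of $t>0$, $h$ is a function on $\mathbb R^4$, and
$$|f|\le\varepsilon^{-4}\mu\ \ (t\le t_*),\qquad |f|\le\varepsilon^2\mu\ \ (t>t_*),\qquad |f_1|,|f_2|\le\varepsilon\mu,\qquad |h|\le\mu^2 .$$
This set is convex, and it is compact and metrizable in the weak-$*$ topology of $L^\infty$. Write $f=f^{\rm in}+f^{\rm out}$, splitting at $t_*$. From each element of $\mathcal C$ we build a pair $(z,\theta)$.

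### Step 1: the slow trajectory

Start at $\sigma(0)=0$. Outside the windows, set $a=0$ and solve
$$\dot\sigma=v(\sigma)+f_1 .$$
The speed is at least $v/2$. When $\sigma$ enters $W_j$, at a time $t_j'$, put
$$\tau=\Omega_j(t-t_j'),\qquad \sigma=\sigma_j-\frac{v_j}{\Omega_j}\xi,\qquad a=s_ja_jb ,$$
and follow the solution of Lemma 5 with
$$\Lambda=\frac{4\delta_j\Omega_j}{v_j},\qquad \tau_*=\Omega_j(t_j-t_j'),\qquad r_1=-\frac{f_1}{v_j},\qquad r_2=\frac{s_jf_2}{a_j\Omega_j}.$$

The hypotheses of the lemma hold. Indeed, $\Lambda\approx\delta\mu^{-1/2}$ and $\rho=O_*(\varepsilon)$. Inductively $t_j'-t_{j-1}=O_*(1/\mu)$, so $\tau_*\ge\Omega_jT_j/2\ge C_0\Lambda$. The trajectory leaves $W_j$ on the right within time $O_*(1/\mu)$ after $t_j$, and the induction continues. In particular, $1+\sigma(t)\asymp\sigma_j$ on $I_j$.

Set $\hat z=\sigma J+a\,e(\sigma)$ for $t\ge0$ and $\hat z=0$ for $t<0$. This is locally Lipschitz, because $e$ vanishes near the ends of each window. In $W_j$ the equations read
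$$\dot\sigma=v_j(1-b^2)+f_1,\qquad 2\dot a=\lambda_j'(\sigma_j)(\sigma-\sigma_j)a+2f_2 .$$
The bound on $\xi b$ gives $(\sigma-\sigma_j)a=O_*(\mu)$. Thus $\dot a=O_*(\mu)$ and
$$2\dot a-\lambda_j(\sigma)a=2f_2+O_*(\delta\mu).$$
Where $e\ne e_j$ we have $|\xi|\ge\Lambda/2$, so $b=O_*(\mu^{1/2}/\delta)$. Therefore (11) gives $\pi_1F=-2v_j(1-b^2)+O_*(\delta\mu)$ throughout $W_j$. Also,
$$\hat z_t=\dot\sigma J+\dot ae+O_*(\mu^{3/2}/\delta).$$
Combining these facts, for almost every $t>0$,
$$
\begin{gathered}
2\hat z_t-L_\sigma\hat z+\Pi_\sigma F=2f_1J+2f_2e+O_*(\delta\mu),\\
\|\hat z_t\|_{C^2(S)}=O_*(\mu),\qquad L_\sigma\hat z_t=O_*(\delta\mu).
\end{gathered} \tag{12}
$$

To account for the second time derivative, define
$$\tilde z(t)=2\int_0^\infty e^{-2s}\hat z(t-s)\,ds=\hat z(t)-\int_0^\infty e^{-2s}\hat z_t(t-s)\,ds .$$
By (12) and $\dot\sigma=O_*(\mu)$,
$$\tilde z_{tt}+2\tilde z_t=2\hat z_t,\qquad |\tilde z-\hat z|_1=O_*(\mu),\qquad L_\sigma(\tilde z-\hat z)=O_*(\delta\mu). \tag{13}$$

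### Step 2: the remaining modes

For real $\lambda\ne0$, let $\mathcal G(t,\lambda)$ be the decaying fundamental solution of $\partial_t^2+2\partial_t-\lambda$. The characteristic roots are $-1\pm\sqrt{1+\lambda}$. The explicit formula for $\mathcal G$ shows that, for $0<d\le\frac12$ and $|\lambda|\ge d$,
$$|\mathcal G(t,\lambda)|\le Ce^{-cd|t|},$$
with absolute constants. For integers $l\ge0$ put
$$y_l(t)=\int_l^{l+1}\mathcal G(t-s,L_{\sigma(l)})\,(1-\Pi_{\sigma(l)})(f^{\rm out}-F)(s)\,ds .$$
If $l\in I_j$, with $j=1$ for $l=0$, the spectral theorem gives
$$\|y_l(t)\|_{L^2(S)}=O_*(\mu_j)\,e^{-cd_j|t-l|}.$$
Interior elliptic estimates give the same bound for $|y_l|_1$. They lose only a power of $\sigma_j$, since the principal part is fixed and the other coefficients are polynomially bounded.

Thus $y=\sum_ly_l$ satisfies $|y|_1=O_*(\mu/\delta)$, and
$$(\partial_t^2+2\partial_t-L_{\sigma(t)})y=(1-\Pi_{\sigma(\lfloor t\rfloor)})(f^{\rm out}-F)+\sum_l(L_{\sigma(l)}-L_{\sigma(t)})y_l .$$
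The difference $L_{\sigma(l)}-L_{\sigma(t)}$ has order one. Since $\dot\sigma=O_*(\mu)$ and $\partial_\sigma\Pi_\sigma=O_*(1/\delta)$, we obtain
$$(\partial_t^2+2\partial_t-L_\sigma)y=(1-\Pi_\sigma)(f^{\rm out}-F)+O_*(\mu^2/\delta^2). \tag{14}$$

### Step 3: the full map and its error

Let $\chi_0(t)$ be a smooth cutoff, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Let $\Gamma$ be the fundamental solution of $\Delta$ on $\mathbb R^4$. Define
$$z^{\rm out}=\chi_0(\tilde z+y),\qquad z^{\rm in}=\mathcal L^{-1}f^{\rm in},\qquad z=z^{\rm out}+z^{\rm in},$$
$$\theta(X)=\int_{\mathbb R^4}\big(\Gamma(X-Y)-\Gamma(Y)\big)\,\varrho(Y)^{-2}h(Y)\,dY .$$
The last integral converges absolutely, and $\varrho^2\Delta\theta=h$. Splitting it into dyadic annuli gives $|D\theta|=O_*(\mu^2)$. Lemma 4 gives $|z^{\rm in}|_1\le C\varepsilon_1^{-11}\mu_1\varrho^{-1/2}$. Since $\mu=\varepsilon^{30}$, we have everywhere
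$$|z-\hat z|_1=O_*(\delta\mu^{1/2}),\qquad |D\theta|=O_*(\mu^2). \tag{15}$$

Let $\mathcal R=\mathcal T(z,\theta)-f^{\rm in}$. The equation is semilinear and $\mathcal Lz^{\rm in}=f^{\rm in}$, so
$$\mathcal R-\mathcal T(z^{\rm out},\theta)=O_*\Big(\big(|z^{\rm out}|_1+|z^{\rm in}|_1+\eta\big)|z^{\rm in}|_1\Big). \tag{16}$$
For $0\le t\le\mu_1^{-1/2}$ the trajectory has not reached $W_1$, and
$$|z^{\rm out}|_1+\eta\le C\mu_1(t+\delta_1^{-1})\le C\mu_1^{1/2}. \tag{17}$$
Up to that time, the right side of (16) is therefore $O(\varepsilon_1^4\mu_1)$. Afterwards (9) applies. So it is $O_*(\delta\mu)$ everywhere.

For $t\le t_*$, equations (4), (13), (14) and (17) now give
$$\mathcal R=O(\mu_1/\delta_1). \tag{18}$$
For $t>t_*$, apply (10) to $z^{\rm out}$. Its error term is $O_*(\delta\mu)$, by (9), (17) and $e^{-t_*}=\varepsilon_1^7$. Substituting (12), (13) and (14) gives
$$\mathcal R=(1-\Pi_\sigma)f+2f_1J+2f_2e+O_*(\delta\mu)\qquad(t>t_*). \tag{19}$$

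### Step 4: the fixed point

Define a new quadruple by
$$
f^{\rm new}=\begin{cases}-\mathcal R,&t\le t_*,\\ (1-\Pi_\sigma)f+2f_1J+2f_2e-\mathcal R,&t>t_*,\end{cases}
\qquad f_i^{\rm new}=\tfrac12\pi_if^{\rm out},\qquad h^{\rm new}=\mathcal H(z,\theta).
$$
By (18) and (19), the two parts of $f^{\rm new}$ are $O_*(\varepsilon^{-3}\mu)$ and $O_*(\varepsilon^3\mu)$. Also $f_i^{\rm new}=O_*(\varepsilon^2\mu)$ and $h^{\rm new}=O_*(\mu^{5/2})$. Each bound gains at least a factor $O_*(\varepsilon)$ over the corresponding bound in $\mathcal C$. So we have defined a map $\mathcal C\to\mathcal C$.

This map is weak-$*$ continuous. To see this, take a convergent sequence in $\mathcal C$.

- The trajectories of Step 1 converge on each bounded time interval. This follows window by window from Arzelà–Ascoli, the uniqueness in Lemma 5, and transversality at entry and exit.
- The operators defining $y_l$ depend continuously on $\sigma(l)$. The tails of $\sum y_l$ and of the integral defining $\theta$ are uniformly small on compact sets. The inverse in Lemma 4 is weakly continuous by its construction.
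- Elliptic estimates then show that $(z,\theta)$ converges in $C^1_{\rm loc}$ and weakly in $W^{2,8}_{\rm loc}$.

Since (3) is semilinear, the new quadruples converge in distributions. They are bounded, so they converge weak-$*$.

The Schauder–Tychonoff theorem gives a fixed point. At a fixed point, $2f_1J+2f_2e=\Pi_\sigma f$ for $t>t_*$, so $\mathcal R=0$ there. For $t\le t_*$ we have $\mathcal R=-f^{\rm in}$. Hence $\mathcal T(z,\theta)=0$ everywhere, and $\varrho^2\Delta\theta=\mathcal H(z,\theta)$.

The corresponding map is $C^1$ and weakly harmonic, so it is smooth. We have proved the following.

**Proposition 6.** *Fix $k$ large and then $\eta$ small. For all signs $s_j$ and all times $T_j\ge\mu_j^{-2}$, there is a smooth harmonic map $u:\mathbb R^4\to(N,G)$ with $\theta(0)=0$ that satisfies (15), where $\hat z$ is a trajectory as in Step 1. There is also such a map with $\theta\equiv\pi/2$ in place of $\theta(0)=0$.*

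For the last assertion, set $\theta\equiv\pi/2$ and omit $h$ from the construction. The second equation in (3) then holds identically.

## 6. Proofs of the theorems

### Compactness

Let $u$ be a map from Proposition 6. We have $\sigma(t)\to\infty$, while $\dot\sigma$, $|z-\sigma J|_1$ and $|D\theta|$ tend to zero uniformly on spheres. For large $R$,
$$|DV|\le\frac{|Dz_2|}{\sqrt{1+|z_2|^2}}\le\frac{C(1+\sigma)}{1+\sigma\sin\phi}\le\frac C{\sin\phi}.$$
The other components have bounded $D$-derivatives. Therefore
$$|du|\le C/|x|\qquad\text{on }\mathbb R^4. \tag{20}$$
Since $x\in\mathbb R^3$, this proves (1).

Let a bar denote the average over $S$, and put $\Theta=\bar\theta+\frac12\bar\theta_t$. By (15), $\theta-\Theta=O_*(\mu^2)$. Suppose that $R_i\to\infty$ and $\Theta(\log R_i)\to\vartheta$. Then $u(R_i\,\cdot)\to\Phi_\vartheta$ in $C^1_{\rm loc}(\{x\ne0\})$. By (20) and dominated convergence, the convergence is strong in $W^{1,2}_{\rm loc}(\mathbb R^4)$.

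So the tangent maps at infinity are exactly the maps $\Phi_\vartheta$ for which $\vartheta$ is a limit point of $\Theta$.

### Proof of Theorem A

Define
$$\kappa_j=\tfrac14a_j^5\ \overline{(1-p)^me_j^5}\,\Big|_{\sigma=\sigma_j}.$$
By Lemma 3(c), $\kappa_j>0$ and $\kappa_j\approx\mu_j^{5/2}$. Apply Proposition 6 with $\theta(0)=0$ and
$$s_j=(-1)^{j+1},\qquad T_j=1/\kappa_j\ge\mu_j^{-2}.$$

Averaging the second equation in (3) gives $\dot\Theta=\frac12\overline{\mathcal H}$ for $t>0$. On $[t_j',t_j]$ we have $\varrho^2\operatorname{tr}(U^*\gamma_1)=3+O_*(\delta)$. By (15) and Step 1,
$$\dot\Theta=s_j\kappa_jb^5\cos\Theta+O_*(\delta\mu^{5/2})$$
on that interval. The rest of $I_j$ has length $O_*(1/\mu)$, and there $\dot\Theta=O_*(\mu^{5/2})$. Using (7), the boundedness of $b$, the Cauchy–Schwarz inequality and $\kappa_jT_j=1$, we obtain
$$\int_{I_j}\big|\dot\Theta-s_j\kappa_j\cos\Theta\big|\,dt=O_*(\varepsilon_j^{1/2}). \tag{21}$$
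By (8), the sum of these errors is as small as we wish. So is $|\Theta(0)|$.

Let $\Xi_0$ be the piecewise linear function with $\Xi_0(0)=0$ and slope $s_j\kappa_j$ on $I_j$. It moves from $0$ to $1$ and back infinitely often. Put $\Xi=\operatorname{artanh}(\sin\Theta)$, so that $\dot\Xi=\dot\Theta/\cos\Theta$.

While $\Xi\in[-1,2]$, the function $\cos\Theta$ is bounded below. So (21) and a continuity argument give $|\Xi-\Xi_0|<\frac12$ for all $t\ge0$. They also show that $\Xi-\Xi_0$ has finite total variation, and hence a limit $c_\infty$.

The set of limit points of $\Xi$ is therefore $[c_\infty,c_\infty+1]$. The set of limit points of $\Theta$ is a nondegenerate compact interval in $(-\pi/2,\pi/2)$. ∎

### Proof of Theorem B

Apply Proposition 6 with $\theta\equiv\pi/2$. The unique tangent map at infinity is $\Phi_{\pi/2}$. Choose the times successively so large that, for $j\ge2$,
$$\epsilon(R)\le\frac1{j\sigma_j}\qquad\text{whenever }\log R\ge t_{j-1}.$$
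For $\log R\in I_j$ we have $V_0=(1+|z_2|^2)^{-1/2}\ge c/\sigma_j$ on the whole sphere $\partial B_R$. On $\Phi_{\pi/2}$ we have $V_0=0$. The quantity in the theorem is therefore at least $cj$, which tends to infinity. ∎

## References

[AS] D. Adams and L. Simon, *Rates of asymptotic convergence near isolated singularities of geometric extrema*, Indiana Univ. Math. J. 37 (1988).

[BC] P. Bizoń and T. Chmaj, *Harmonic maps between spheres*, Proc. Roy. Soc. London Ser. A 453 (1997).

[CP] R. Caniato and D. Parise, *Symmetric log-epiperimetric inequality for harmonic maps with analytic target and applications*, arXiv:2505.08152.

[CW] K. Corlette and R. M. Wald, *Morse theory and infinite families of harmonic maps between spheres*, Comm. Math. Phys. 215 (2001).

[GW] R. Gulliver and B. White, *The rate of convergence of a harmonic map at a singular point*, Math. Ann. 283 (1989).

[JK] W. Jäger and H. Kaul, *Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems*, J. Reine Angew. Math. 343 (1983).

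[JLY] W. Jiang, C. Li and W. Yu, *Prescribed singular sets for stationary harmonic maps*, arXiv:2609.21443.

[LW] S. Li and Z. Wang, *A stationary harmonic map with a nonstationary tangent map*, arXiv:2610.17938.

[S1] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983), 525–571.

[S2] L. Simon, *Isolated singularities of extrema of geometric variational problems*, Lecture Notes in Math. 1161, Springer, 1985, 206–277.

[W] B. White, *Nonunique tangent maps at isolated singularities of harmonic maps*, Bull. Amer. Math. Soc. 26 (1992).
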